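# Weak continuity and smoothing for products of any number of nonresonant waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi_1,\dots,\varphi_n$ be nonconstant real analytic functions on a planar domain. We prove that the product $\prod_j f_j\circ\varphi_j$ is weakly continuous in the bounded functions $f_j$ if and only if there is no nontrivial relation $\sum_j F_j\circ\varphi_j=0$. This extends the trilinear theorem of Joly, Métivier and Rauch to every $n$. It follows from a smoothing inequality with decay $\exp(-c(\log\lambda)^{\gamma})$ at frequency $\lambda$. The proof combines Peluse's degree-lowering scheme with a new sublevel set inequality for any number of summands.

## 1. Introduction

Let $U\subset\mathbb R^2$ be open, let $n\ge2$, and let $\varphi_1,\dots,\varphi_n:U\to\mathbb R$ be smooth. We say that the product is *weakly continuous* if weak-$*$ convergence $f_j^\nu\rightharpoonup f_j$ in $L^\infty(\mathbb R)$ implies
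$$\prod_j f_j^\nu\circ\varphi_j\rightharpoonup\prod_j f_j\circ\varphi_j\quad\text{weak-}*\text{ in }L^\infty(U).$$
For analytic $\varphi_j$, the obvious obstruction is a *resonance*: an identity $\sum_jF_j\circ\varphi_j=0$ on some disc, with $F_j$ real analytic and not all constant. The problem is whether this is the only obstruction. Its quantitative form, posed by Christ [C1, §1.2], asks when
$$\Lambda(f_1,\dots,f_n)=\int\chi(x)\prod_{j=1}^n f_j(\varphi_j(x))\,dx,\qquad \chi\in C_c^\infty(U),$$
is small as soon as one $f_j$ has high frequency.

### Previous results

- For $n=3$, weak continuity is the trilinear compensated compactness theorem of Joly, Métivier and Rauch [JMR]. Power decay was proved by Bourgain [B] in a special case, and by Christ [C1] and Christ–Zhou [CZ] for analytic maps.
- For $n=4$, Christ [C2] proved power decay, and hence weak continuity, for analytic maps satisfying three auxiliary hypotheses. He stated the belief that these hypotheses can be omitted.
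- For $n\ge5$, the only results I know concern special translation-invariant patterns, such as $x,x+P_1(t),\dots,x+P_{n-1}(t)$ with polynomials of distinct degrees [KMPW].
- The main ingredient of [C2] is a sublevel set inequality with three summands, proved in [C3] under an auxiliary hypothesis. That paper treats more summands only for linear $\varphi_j$, and raises the general case as a problem.

### New results

Call $(\varphi_j)$ *transversal* at $x$ if the gradients $\nabla\varphi_j(x)$ are pairwise independent. Call it *nonresonant* at $x$ if the only formal power series $F_j$ at $\varphi_j(x)$ satisfying $\sum_jF_j\circ\varphi_j=0$ formally at $x$ are constants. Let $S_\lambda$ be the Fourier multiplier $\psi(\xi/\lambda)$, where $\psi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$.

**Theorem A (smoothing).** *Suppose that $(\varphi_j)$ is transversal and nonresonant at every point of $U$. Put $\gamma_n=1/(1\cdot3\cdots(2n-3))$. There are $c,C>0$ such that, for all measurable $f_j$ with $|f_j|\le1$ and all $\lambda\ge2$,*
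$$|\Lambda(f_1,\dots,f_n)-\Lambda(S_\lambda f_1,\dots,S_\lambda f_n)|\le C\exp\big(-c(\log\lambda)^{\gamma_n}\big).$$

**Theorem B (weak continuity).**

1. *If $U$ is connected and the $\varphi_j$ are nonconstant and real analytic, then the product is weakly continuous if and only if there is no resonance.*
2. *If the $\varphi_j$ are smooth, and transversal and nonresonant almost everywhere, then the product is weakly continuous.*
3. *In the setting of (2), let $X_j$ be smooth nowhere vanishing vector fields with $X_j\varphi_j=0$. If $u_j^\nu\rightharpoonup u_j$ in $L^\infty(U)$ and $X_ju_j^\nu$ is bounded in $L^1_{\rm loc}$, then $\prod_ju_j^\nu\rightharpoonup\prod_ju_j$.*

Part (3) applies to $C^1$ functions of the components of uniformly bounded solutions of a nonresonant semilinear hyperbolic system $X_ju_j=b_j(x,u_1,\dots,u_n)$ with continuous $b_j$. So the Young measure of such a sequence is the tensor product of the Young measures of its components, for every $n$.

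For the third theorem, let $\varphi_1,\dots,\varphi_m$ be transversal submersions, and let $a_1,\dots,a_m$ be smooth, real and nowhere zero. For a tuple $g=(g_j)$ of real functions of one variable, write
$$Tg(x)=\sum_{j=1}^m a_j(x)\,g_j(\varphi_j(x)),\qquad |g|(x)=\max_j|g_j(\varphi_j(x))|.$$
Call $T$ *rigid* at $x$ if $Tg=0$ has no nonzero formal power series solution at $x$.

**Theorem C (sublevel sets).** *Suppose that $T$ is rigid at every point of a compact set $K$. There is $C$ such that, for all measurable $g$ and all $0<\delta<1/2$,*
$$\Big|\Big\{x\in K:\ |Tg(x)|\le1,\ \ |g|(x)\ge\exp\big(C\log^{2m-1}(1/\delta)\big)\Big\}\Big|\le\delta .$$

No auxiliary hypotheses appear, so the theorems cover new cases already for $n=4$ and $m=3$. Theorem B settles the weak continuity problem. I do not obtain the power decay that Christ asks for. Where [C2] and [C3] apply, their rates are better than ours.

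### Method

The proof of Theorem A follows the degree-lowering scheme of Peluse [P]; see also [PP]. After differencing, the theorem for a shorter pattern gives Fourier control, where Cauchy–Schwarz alone would give only control by a high Gowers norm. Applying this to dual functions replaces the $f_j$ by characters one at a time. A "major arc" statement then constrains the frequencies. Here the characters are local and the major arc statement is Theorem C. The use of local frequencies and sublevel sets in this problem is due to Christ [C1, C2].

Theorem C also passes to a shorter pattern. If two approximate solutions share a component, their difference solves an equation with $m-1$ terms. We use this to continue local polynomial solutions to larger and larger squares. The continuation is modelled on the Krylov–Safonov "ink spots" argument [KS], with a new potential in place of Lebesgue measure.

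Besides textbook facts, we use only the Remez inequality [BG]. If $R$ is a polynomial of degree at most $D$ on an interval or square $I$, and $S\subset I$ has $|S|\ge\tau|I|$, then
$$\sup_I|R|\le C_D\,\tau^{-D}\sup_S|R|.$$

## 2. Jets

The next lemma is elementary. Inequalities like (2.1) appear in [C2, C3].

**Lemma 1.** *(a) If $T$ is rigid at $x_0$, then it is rigid near $x_0$. Moreover there are $D\ge m$ and $C$ such that, for $x$ near $x_0$ and all tuples $P$ of polynomials of degree at most $D$,*
$$\sum_j\sum_{k\le D}|P_j^{(k)}(\varphi_j(x))|\le C\sum_{|\alpha|\le D}|\partial^\alpha TP(x)|.\tag{2.1}$$
*(b) For analytic $a_j$ and $\varphi_j$, the formal solutions of $Tg=0$ at any point converge and form a finite-dimensional space.*

*Proof.* The $k$th derivative of $Tg$ in a direction $v$ is $\sum_ja_j\,g_j^{(k)}(\varphi_j)\,(d\varphi_j(v))^k$, plus terms involving lower derivatives of $g$. For $k\ge m-1$, the binary forms $(d\varphi_j)^k$ are linearly independent, by Vandermonde. Hence:

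$(*)$ For $k\ge m-1$, each $g_j^{(k)}\circ\varphi_j$ is a linear combination, with smooth coefficients, of the $k$th derivatives of $Tg$ and the functions $g_i^{(l)}\circ\varphi_i$ with $l<k$.

Let $V_k$ be the space of tuples $P$ of degree at most $k$ for which $TP$ has zero $k$-jet at $x_0$. By $(*)$, truncation $V_{k+1}\to V_k$ is injective for $k\ge m$, so it is bijective for large $k$. Rigidity therefore gives $V_D=0$ for some $D\ge m$. Injectivity of a continuous family of matrices is an open condition, which gives (2.1). Together with $(*)$, this gives rigidity near $x_0$.

For (b), restrict to a line through the point that is transversal to all the level curves. By $(*)$, the vector $(g_j^{(l)}\circ\varphi_j)_{j\le m,\,l<m}$ solves an analytic linear system of ordinary differential equations on this line. ∎

The following observation links rigidity to nonresonance. Let $\varphi_1,\dots,\varphi_n$ be transversal, and use coordinates with $\varphi_1=x_1$. Then
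$$(\varphi_j)_{j=1}^n\text{ is nonresonant at }x\iff g\mapsto\sum_{j=2}^n(\partial_2\varphi_j)\,g_j\circ\varphi_j\text{ is rigid at }x.\tag{2.2}$$
To see this, put $g_j=F_j'$ and note that a series killed by $\partial_2$ is a series in $\varphi_1$. The coefficients $\partial_2\varphi_j$ are nonzero by transversality.

## 3. Solutions on almost all of a square

Sections 3–6 prove Theorem C by induction on $m$. The case $m=1$ is trivial, so let $m\ge2$. Deleting a summand preserves rigidity, so the induction hypothesis applies to every sum of $m-1$ of the terms.

By compactness, it suffices to work in a small square $Q_0$ on which (2.1) holds, in coordinates with $\varphi_1=x_1$ and $\varphi_2=x_2$. We assume $|Q_0|\le1$. All squares are axis-parallel and contained in $Q_0$. A *polynomial tuple* has degree at most $D$, and $\|P\|_Q=\sup_{x\in Q}|P|(x)$.

If $Q$ has side $\rho$, then $\varphi_j(Q)$ is an interval of length comparable to $\rho$, and
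$$|Q\cap\varphi_j^{-1}(S)|\le C\rho\,|S\cap\varphi_j(Q)|.\tag{3.1}$$

Let $\Psi$ be the degree $D$ Taylor polynomial of $TP$ at the centre of $Q$. By (2.1), all the $P_j$ and their derivatives are $O(\rho^{-D}\sup_Q|\Psi|)$ on $\varphi_j(Q_0)$. Taylor's theorem gives
$$\sup_Q|TP-\Psi|\le C\rho\sup_Q|\Psi|.\tag{3.2}$$
For small $Q_0$, these bounds and the Remez inequality give the following.

- **(R1)** If $S\subset Q$ and $|S|\ge|Q|/2$, then $\sup_Q|TP|\le C\sup_S|TP|$.
- **(R2)** If $\widehat Q\supset Q$ has $L$ times the side of $Q$, then $\sup_{\widehat Q}|TP|\le C_L\sup_Q|TP|$.
- **(R3)** $\|P\|_{Q_0}\le C_{Q_0}\sup_{Q_0}|TP|$.

**Lemma 2.** *There are $\eta_0\in(0,1/10)$ and $C$ such that the following holds if $Q_0$ is small enough. Let $h$ be a measurable tuple with $|Th|\le t$ on a square $Q$, outside a set of measure $\eta_0|Q|$. Then there is a polynomial tuple $P$ with $\sup_Q|TP|\le Ct$ such that $|h-P|\le Ct$ on at least three quarters of $Q$.*

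*Proof.* Take $t=1$. Fix a small constant $\kappa\le1/4$, and let
$$q(h)=\inf\big\{N:\ |\{x\in Q:|h|(x)>N\}|\le\kappa|Q|\big\}.$$
Put $N=1+\inf_Pq(h-P)$ and choose $P$ with $q(h-P)<N$. By (R1), $\sup_Q|TP|\le CN$. So it suffices to bound $N$.

If this is impossible, there is a sequence of examples in which the sides and the exceptional proportions tend to $0$ and $N_\nu\to\infty$. Rescale each square to $\square=(-\frac12,\frac12)^2$, and rescale the variable of each $h_j$ by the same factor about the image of the centre.

Pass to a subsequence. The rescaled maps $\varphi_j^\nu$ converge smoothly to pairwise independent linear forms $\ell_j$, and the coefficients $a_j^\nu$ converge smoothly to constants $\alpha_j\neq0$. By (3.2), the rescaled functions $TP/N$ converge uniformly to a polynomial $\Psi$ of degree at most $D$. The rescaled tuples $u^\nu=(h-P)/N$ satisfy
$$\Psi+\sum_ja_j^\nu\,u_j^\nu\circ\varphi_j^\nu\to0\quad\text{in measure on }\square.\tag{3.3}$$
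Also $q(u^\nu)<1$, and $q(u^\nu-v)\ge1-1/N_\nu$ for every polynomial tuple $v$.

*Step 1: local boundedness.* Say that $u_j$ is *tame* at $y$ if there are a neighbourhood $I$ of $y$ and a constant $C'$ with $|\{|u_j^\nu|>C'\}\cap I|\to0$.

By Fubini, for $y$ outside a set of measure $o(1)$, the left side of (3.3) has modulus at most $1$ on all but length $o(1)$ of the curve $\varphi_j^\nu=y$. Each $\varphi_i^\nu$ with $i\ne j$ is bi-Lipschitz along this curve. This has two consequences.

First, since $q(u^\nu)<1$, the set $\{|u_i^\nu|>1\}$ has measure $O(\kappa)$ in the image of the disc $|z|\le1/4$. Its preimage therefore occupies length $O(\kappa)$ on each level curve of $\varphi_j^\nu$ in this disc. If $\kappa$ is small, solving (3.3) for $u_j^\nu$ shows that each $u_j$ is tame at $0$.

Second, if $z\in\square$ and $u_i$ is tame at $\ell_i(z)$ for all $i\ne j$, then $u_j$ is tame at $\ell_j(z)$.

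Let $J_j$ be the component of $0$ in the open set where $u_j$ is tame. Suppose that the convex set $\{z\in\square:\ell_j(z)\in J_j\text{ for all }j\}$ is not all of $\square$. Since the $\ell_j$ are pairwise independent, its boundary contains a point $z\in\square$ at which exactly one $\ell_j(z)$ is an endpoint of $J_j$. This contradicts the second consequence. Thus $u_j$ is tame throughout $\ell_j(\square)$.

*Step 2: convergence.* Near any $z\in\square$, replace the $u_i^\nu$ by $0$ where they exceed their tameness bounds. Then (3.3) holds in $L^1$ near $z$. Divide it by $a_j^\nu$ and average along the curves $\varphi_j^\nu=y$ with a smooth weight. For $i\ne j$, the substitution $y'=\varphi_i^\nu$ turns the $i$th term into $\int u_i^\nu(y')k_i^\nu(y,y')\,dy'$, with $k_i^\nu$ bounded in $C^1$.

So $u_j^\nu$ is locally within $o(1)$, in measure, of a uniformly bounded and uniformly Lipschitz function. By Arzelà–Ascoli, a subsequence converges locally in measure to a continuous function $v_j$, and $\Psi+\sum_j\alpha_jv_j\circ\ell_j=0$ on $\square$.

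Apply $D+1$ directional derivatives to this identity in the sense of distributions. Choose one along $\ker\ell_i$ for each $i\ne j$, and none along $\ker\ell_j$. This gives $v_j^{(D+1)}=0$. Hence $v$ is a polynomial tuple with $q(u^\nu-v)\to0$, a contradiction. ∎

## 4. One component determines the others

Fix the measurable tuple $g$ and a small $\theta>0$. A pair $(Q,P)$, consisting of a square and a polynomial tuple, is *$t$-popular* if:

- $\sup_Q|TP|\le t$;
- for every $j$, we have $|g_j-P_j|\le t$ on a subset of $\varphi_j(Q)$ of relative measure at least $\theta$.

The next lemma is the only place where the induction hypothesis on $m$ is used.

**Lemma 3.** *There is $\omega\le\exp(C\log^{2m-3}(1/\theta))$ such that, for each $t>0$, some set $Z_t$ of measure at most $\theta$ has the following property. Let $(Q,P)$ and $(Q',P')$ be $t$-popular, with $Q'\subset Q$. Suppose that some $x\in Q'\setminus Z_t$ satisfies $|g-P'|(x)\le t$, and satisfies $|(g_j-P_j)(\varphi_j(x))|\le t$ for one index $j$. Then $\|P-P'\|_{Q'}\le\omega t$.*

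*Proof.* *Step 1: short lists of polynomials.* Fix an index $i$. Consider pairs $(I,R)$, where $I\subset\varphi_i(Q_0)$ is an interval and $R$ is a polynomial of degree at most $D$. Call the pair *dense* if
$$S(I,R)=\{y\in I:|g_i(y)-R(y)|\le t\}$$
has measure at least $\theta|I|$.

Go through the dyadic classes of lengths in decreasing order. Within a class, keep selecting dense pairs for which a part of $S(I,R)$ of measure at least $\theta|I|/2$ is not covered by the sets $S$ of pairs already selected. Each class is finished after finitely many selections. The selected pairs $(I_k,R_k)$ satisfy $\sum_k|I_k|\le C/\theta$.

Let $n(y)$ count the $k$ with $y\in15I_k$, and put $n_0=\lceil\theta^{-3}\rceil$. Then $n(y)\le n_0$ outside a set of measure $O(\theta^2)$.

Suppose that $n(y)\le n_0$ and that $(I,R)$ is dense with $y\in I$. A part of $S(I,R)$ of measure at least $\theta|I|/2$ is covered by sets $S(I_k,R_k)$ with $|I_k|\ge|I|/2$ and $I_k\cap I\neq\emptyset$. These $k$ satisfy $I\subset5I_k$, so there are at most $n_0$ of them. By the Remez inequality, one of them satisfies
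$$I\subset5I_k,\qquad\sup_I|R-R_k|\le\theta^{-C}t.\tag{4.1}$$

*Step 2: removing crossings.* Consider each $l$ such that $5I_l$ contains a point with $n(y)\le n_0$. There are at most $n_0$ indices $k$ with $|I_k|\ge|I_l|$ and $5I_k\cap5I_l\ne\emptyset$, because then $5I_l\subset15I_k$. For each such $k$, remove the points $y\in5I_l$ where
$$|R_k(y)-R_l(y)|<\theta^{C}\sup_{5I_l}|R_k-R_l|.$$
For large $C$ these points have measure at most $\theta^6|I_l|$, by the Remez inequality.

Let $Y_i$ consist of all removed points and all points with $n(y)>n_0$. Then $|Y_i|=O(\theta^2)$. If $(I,R)$ and $(I',R')$ are dense, $I'\subset I$ and $y\in I'\setminus Y_i$, then applying (4.1) to both pairs gives
$$\sup_{I'}|R-R'|\le\theta^{-C}\big(t+|R(y)-R'(y)|\big).\tag{4.2}$$

*Step 3: the shorter equation.* Choose measurable functions $r_{i,1},\dots,r_{i,n_0}$ that list, for $y\notin Y_i$, the values $R_k(y)$ with $y\in5I_k$.

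For each $j$ and each choice of $(k_i)_{i\ne j}$, apply Theorem C with $m-1$ terms to a suitable multiple of $(g_i-r_{i,k_i})_{i\ne j}$, taking $\delta=\theta^2n_0^{-m}$. Given a constant $C'$, this shows that outside a set of total measure $O(\theta^2)$,
$$\Big|\sum_{i\ne j}a_i\,(g_i-r_{i,k_i})\circ\varphi_i\Big|\le\theta^{-C'}t\ \Longrightarrow\ \max_{i\ne j}|(g_i-r_{i,k_i})\circ\varphi_i|\le\omega't,\tag{4.3}$$
where $\omega'=\exp(C\log^{2m-3}(1/\theta))$. Let $Z_t$ be the union of this exceptional set and the sets $Q_0\cap\varphi_i^{-1}(Y_i)$.

Now take $x,P,P'$ as in the statement. Then
$$|T(g-P)(x)|\le|T(g-P')(x)|+2t\le Ct,$$
and the $j$th term of $T(g-P)(x)$ is $O(t)$. By (4.1), each $P_i(\varphi_i(x))$ is within $\theta^{-C}t$ of some $r_{i,k_i}(\varphi_i(x))$. Thus (4.3) applies if $C'$ is large, and gives $|g-P|(x)\le(\omega'+\theta^{-C})t$. This bounds $|P-P'|(x)$, and (4.2) completes the proof. ∎

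## 5. Pieces and their potential

Let $L$ be a large integer, fixed in Lemma 4. From now on, squares belong to the half-open $L$-adic grid of $Q_0$, so each has $L^2$ children.

For a square $Q$ and a compact set $A\subset Q$, define
$$F_j=Q\cap\varphi_j^{-1}(\varphi_j(A))\quad(1\le j\le m),\qquad F_0=F_1\cap F_2,\qquad w_j=|F_j|/|Q|.$$
Since $\varphi_1$ and $\varphi_2$ are the coordinates, $w_0=w_1w_2$. Put
$$G=\prod_{j=0}^m|F_j|^{\frac1{m+1}},\qquad G^*=\sum_{q\text{ child of }Q}\ \prod_{j=0}^m|F_j\cap q|^{\frac1{m+1}},\qquad H=G+G^*.$$
Hölder's inequality gives $G^*\le G$.

A *piece of precision $t$* is a triple $p=(Q_p,A_p,P_p)$, where $A_p\subset Q_p$ is compact and $P_p$ is a polynomial tuple with
$$\sup_{Q_p}|TP_p|\le t,\qquad |g-P_p|\le t\ \text{ on }A_p.$$
A finite family $\mathcal U$ of pieces is *admissible* if, for each $0\le j\le m$, the sets $F_j(p)$ are pairwise disjoint. The squares themselves may overlap.

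We write $G(\mathcal U)=\sum_pG(p)$, and similarly for $G^*$ and $H$. By Hölder's inequality, an admissible family inside $Q$ has $H(\mathcal U)\le2|Q|$.

Suppose that all squares of an admissible family $\mathcal U$ lie strictly inside $Q$. Its *hull* in $Q$ is $\overline{\mathcal U}=(Q,\bigcup_pA_p)$. Each $F_j(\overline{\mathcal U})$ contains the disjoint sets $F_j(p)$. Hölder's inequality, in $Q$ and in each child, gives
$$G(\overline{\mathcal U})\ge G^*(\overline{\mathcal U})\ge G(\mathcal U),\qquad\text{so}\qquad H(\overline{\mathcal U})\ge H(\mathcal U).\tag{5.1}$$

Given $0<\beta<1/4$, call a piece or hull *heavy* if $G\ge\beta|Q|$, and *light* otherwise. In any admissible family,
$$\sum_{p\text{ light}}H(p)\le C\beta^{1/(4m+4)}.\tag{5.2}$$
Indeed, a light piece has $w_j\le\beta^{1/2}$ for some $j\ge1$. If $w_1\le\beta^{1/4}$, then $|F_0|\le\beta^{1/4}|F_2|$. Otherwise $|F_j|\le\beta^{1/4}|F_1|$. Split the light pieces according to these cases, and apply Hölder's inequality and disjointness in each class.

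The next lemma says that if passing to the hull gains little potential, then many of the pieces come from one polynomial tuple.

**Lemma 4.** *There are $L$, $\eta\in(0,1)$ and $C$, independent of $\beta$, with the following property. Let $\mathcal U$ be an admissible family of precision $t$, with squares strictly inside $Q$. Suppose that its hull is heavy and that $H(\overline{\mathcal U})\le(1+\eta)H(\mathcal U)$. Then there is a polynomial tuple $P$ with $\sup_Q|TP|\le\beta^{-C}t$ and*
$$G\big(\{p\in\mathcal U:\|P-P_p\|_{Q_p}\le\beta^{-C}t\}\big)\ge\beta|Q|/5 .$$

*Proof.* Here $o(1)$ refers to $\eta\to0$ with $L$ fixed, uniformly in all other data. Write $\overline F_j=F_j(\overline{\mathcal U})$ and $\sigma_j=|\overline F_j|/|Q|$. Heaviness gives $\sigma_j\ge\beta^{m+1}$. The hypothesis and (5.1) give
$$G(\mathcal U)\ge G^*(\mathcal U)\ge(1-2\eta)\,G(\overline{\mathcal U}).\tag{5.3}$$

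*Step 1: most pieces have the same densities as the hull.* Put $\nu_p=|Q_p|/|Q|$ and $u_j(p)=w_j(p)/\sigma_j$. Let $\mu_p$ be the arithmetic mean of $u_0(p),\dots,u_m(p)$, and let $\mu_p'$ be their geometric mean. Disjointness gives $\sum\nu_p\mu_p\le1$, and (5.3) gives $\sum\nu_p\mu_p'\ge1-2\eta$.

Call $p$ *balanced* if $\mu_p'>(1-\sqrt\eta)\mu_p$. The unbalanced pieces contribute at most $2\sqrt\eta$ to $\sum\nu_p\mu_p$. For a balanced piece, near equality of the two means gives $u_j(p)=(1+o(1))\mu_p$ for all $j$. Since $u_0=u_1u_2$, this forces $u_j(p)=1+o(1)$. So the balanced pieces have total area $(1+o(1))|Q|$.

By the bound for $G^*$ in (5.3), the same argument applies to the pairs $(p,q)$, where $q$ is a child of $Q_p$, with the sets $F_j(p)\cap q$. The quantity $\nu\mu$ is additive over children. Hence the balanced children of unbalanced pieces have total area $o(|Q|)$. It follows that the unbalanced children of balanced pieces also have total area $o(|Q|)$.

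Call $p$ *regular* if it and all its children are balanced. Since $L$ is fixed, the regular pieces have total area $(1+o(1))|Q|$.

*Step 2: the regular squares nearly tile $Q$.* For regular $p$, let $B_p=(\overline F_1\cap Q_p)\setminus F_1(p)$. This is a union of vertical segments of $Q_p$, so
$$|B_p\cap F_2(p)|=w_2(p)|B_p|.$$
The sets $B_p\cap F_2(p)$ are disjoint. By admissibility they lie in $\overline F_0\setminus\bigcup_{p'}F_0(p')$, which has measure $o(\sigma_1\sigma_2|Q|)$ by Step 1. Hence $\sum_p|B_p|=o(\sigma_1|Q|)$.

For each maximal square among those of the regular pieces, *select* one regular piece with that square. Every other regular piece $p'$ has $F_1(p')\subset B_p$ for some selected $p$. So these other pieces have total area $o(|Q|)$.

The selected squares are therefore disjoint and cover all but $o(|Q|)$ of $Q$. Moreover,
$$W_j=\overline F_j\setminus\bigcup_{p\text{ selected}}F_j(p)\qquad\text{satisfies}\qquad|W_j|=o(\sigma_j|Q|).$$

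*Step 3: consistency along level curves.* Let $\rho_p$ be the side of $Q_p$. Call a point $x$ of a selected square $Q_p$ *good* if:

- its distance to $\partial Q_p$ is at least $C_1\rho_p/L$;
- for each $j\geq 1$, the Hardy–Littlewood maximal function of $1_{W_j}$ at $x$ is at most $c_1\sigma_j$.

Here $C_1$ is large and $c_1$ is small, both independent of $L$. By the maximal inequality, the good points cover all but a proportion $O(1/L)+o(1)$ of $Q$. Choose $L$, and then $\eta$, so that there is a compact set $\Gamma$ of good points with $|\Gamma|\ge(1-\eta_0)|Q|$.

Suppose that $x\in Q_p$ and $x'\in Q_{p'}$ are good, with $p,p'$ selected, $\rho_{p'}\le\rho_p$ and $\varphi_j(x)=\varphi_j(x')=y$. Let $I=\varphi_j(q)$, where $q$ is the child of $Q_{p'}$ containing $x'$. Since $q$ is balanced, (3.1) gives
$$|I\cap\varphi_j(A_{p'})|\ge c\sigma_j|I|.$$

Put $S=(I\cap\varphi_j(A_{p'}))\setminus\varphi_j(A_p)$. Take a disc about $x$ whose radius is a large constant times $|I|$. It lies in $Q_p$ if $C_1$ is large. It meets $\varphi_j^{-1}(S)$ in a subset of $W_j$ of measure at least $c|I||S|$. Hence $|S|\le Cc_1\sigma_j|I|$.

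For small $c_1$, the set $I\cap\varphi_j(A_p)\cap\varphi_j(A_{p'})$ therefore has measure at least $c\sigma_j|I|/2$. On this set, both $P_{p,j}$ and $P_{p',j}$ are within $t$ of $g_j$. The Remez inequality gives
$$|P_{p,j}(y)-P_{p',j}(y)|\le\beta^{-C}t.\tag{5.4}$$

*Step 4: gluing.* Order the selected pieces. Define $h_j(y)=P_{p,j}(y)$ for the first $p$ with $y\in\varphi_j(\Gamma\cap Q_p)$, and put $h_j(y)=0$ if there is none. By (5.4), $|h-P_p|\le\beta^{-C}t$ on $\Gamma\cap Q_p$. Hence $|Th|\le\beta^{-C}t$ on $\Gamma$.

Lemma 2 gives a polynomial tuple $P$ with $\sup_Q|TP|\le\beta^{-C}t$, such that $|h-P|\le\beta^{-C}t$ on a subset of $\Gamma$ of measure at least $|Q|/2$. The selected squares in which this subset has density at least $1/4$ have total area at least $|Q|/4$. On each of them, (3.1) and the Remez inequality give $\|P-P_p\|_{Q_p}\le\beta^{-C}t$.

Finally, $G(p)=(1+o(1))\nu_pG(\overline{\mathcal U})$ for these pieces, so their total $G$ is at least $\beta|Q|/5$. ∎

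## 6. Proof of Theorem C

We may assume that $\delta$ is small. Suppose that
$$E_0=\{x\in Q_0:\ |Tg(x)|\le1,\ |g|(x)\ge B\}$$
has measure greater than $\delta$. We must bound $B$. Choose large constants $C_2,C_3,C_4$ in that order, and put
$$\beta=\delta^{C_2},\qquad\theta=\beta^{m+2},\qquad\Omega=\max(\omega,\beta^{-C_3}),\qquad N=\lceil C_4\log^2(1/\delta)\rceil,$$
with $\omega$ as in Lemma 3. We will prove
$$B\le C\Omega^N.\tag{6.1}$$
This suffices, since $N\log\Omega\le C\log^{2m-1}(1/\delta)$.

By Lusin's theorem there is a compact set
$$E\subset E_0\setminus\bigcup_{k=0}^NZ_{\Omega^k},\qquad|E|\ge\delta/2,$$
on which all the $g_j\circ\varphi_j$ are continuous. All pieces below have $A_p\subset E$.

**The initial family.** In a sufficiently fine generation of the grid, the squares in which $E$ has density at least $1/2$ contain half of $E$. In each such square $Q$, choose a compact set $A\subset E\cap Q$ with $|A|\ge|E\cap Q|/2$. Let $P$ be the constant tuple given by the values of the $g_j\circ\varphi_j$ at one point of $A$.

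If the generation is fine enough, these pieces have precision $2\le\Omega$. They form an admissible family. Since $G\ge|A|$, they are heavy and their total $H$ is at least $\delta/8$.

**Claim.** *There is $C_5$, independent of $C_4$, with the following property. Let $\mathcal P$ be an admissible family of heavy pieces of precision $t=\Omega^k$. Suppose that $H(\mathcal P)\ge\delta/8$ and $k+C_5\log(1/\delta)\le N$. If (6.1) fails, then there is an admissible family $\mathcal P'$ of heavy pieces of precision $\Omega^{k'}$ with*
$$k'\le k+C_5\log(1/\delta),\qquad H(\mathcal P')\ge(1+\eta/4)H(\mathcal P).$$

Admissible families have $H\le2$. So $O(\log(1/\delta))$ applications of the claim give a contradiction, and these applications are allowed if $C_4$ is large. Thus the claim implies (6.1).

*Proof of the claim.* We remove pieces from $\mathcal P$ in rounds. Let $\mathcal R$ be the family of remaining pieces. A *seed* is a pair $(Q,P)$ with $\sup_Q|TP|\le\Omega t$ and
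$$G\big(\{p\in\mathcal R:\ Q_p\subset Q,\ \|P-P_p\|_{Q_p}\le\Omega t\}\big)\ge\beta|Q|/5.$$
Every remaining piece gives a seed. Choose a seed $(Q,P)$ with $Q$ as large as possible.

If $Q=Q_0$, then (R3) gives $\|P\|_{Q_0}\le C\Omega t$. Evaluating at a point of one of the sets $A_p$ involved gives (6.1). So we may assume that $Q$ has a parent $\widehat Q$. By maximality, all remaining squares are smaller than $\widehat Q$.

For $i\ge0$, put
$$\mathcal U_i=\{p\in\mathcal R:\ Q_p\subset\widehat Q,\ \|P-P_p\|_{Q_p}\le\Omega^{2i+1}t\}.$$
These families increase with $i$, and $\beta|\widehat Q|/(5L^2)\le H(\mathcal U_i)\le2|\widehat Q|$. So there is $i\le C\log(1/\beta)$ with
$$H(\mathcal U_{i+1})\le(1+\eta/2)H(\mathcal U_i).\tag{6.2}$$
Create the new piece
$$\hat p=\Big(\widehat Q,\ \bigcup_{p\in\mathcal U_i}A_p,\ P\Big).$$
By (R2), it has precision $t'=\Omega^{2i+2}t$. Remove all of $\mathcal U_{i+1}$ from $\mathcal R$, and repeat until $\mathcal R$ is empty.

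*The new pieces form an admissible family.* Since $G(\hat p)\ge\beta|\widehat Q|/(5L^2)$, we have $w_j(\hat p)\ge c\beta^{m+1}$ for all $j$. By (3.1), the pair $(\widehat Q,P)$ is $t'$-popular. The same holds for $(Q_p,P_p)$ whenever $p\in\mathcal P$.

Suppose that $p\in\mathcal R$ has $Q_p\subset\widehat Q$, and that $\varphi_j(A_p)$ meets $\varphi_j(A_{\hat p})$ for some $j$. Then some $x\in A_p$ satisfies $|(g_j-P_j)(\varphi_j(x))|\le t'$. Since $x\notin Z_{t'}$, Lemma 3 gives $\|P-P_p\|_{Q_p}\le\Omega t'$. Thus $p\in\mathcal U_{i+1}$, and $p$ is removed in this round.

The size of the largest seed cannot increase as $\mathcal R$ shrinks. So the square of a later new piece is either disjoint from $\widehat Q$ or contained in it. In the second case, its projections $\varphi_j(A)$ avoid those of $\hat p$, by the preceding paragraph. This proves admissibility.

*The potential grows.* By (5.1), $H(\hat p)\ge H(\mathcal U_i)$. If $\hat p$ is heavy, then
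$$H(\hat p)>(1+\eta)H(\mathcal U_i),$$
since otherwise Lemma 4 would produce a seed on $\widehat Q$, contrary to maximality.

Let $\mathcal P'$ consist of the heavy new pieces. The removed families $\mathcal U_{i+1}$ partition $\mathcal P$. Hence (6.2) and (5.2) give
$$H(\mathcal P')\ge(1+\eta)\Big(\frac{H(\mathcal P)}{1+\eta/2}-C\beta^{1/(4m+4)}\Big)\ge(1+\eta/4)H(\mathcal P),$$
provided that $C_2$ is large. This proves the claim and Theorem C. ∎

## 7. Degree lowering: proof of Theorem A

Write $e(u)=e^{2\pi\sqrt{-1}\,u}$, and let $\|f\|_*=\sup_I|\int_If|$, the supremum being over bounded intervals.

Using a partition of unity, we may assume that each pair $(\varphi_i,\varphi_k)$ with $i\neq k$ maps a neighbourhood of $\operatorname{supp}\chi$ diffeomorphically onto a rectangle. Jacobians are absorbed into $\chi$. Fix a bounded interval $J$ containing all the sets $\varphi_j(\operatorname{supp}\chi)$.

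**Proposition 5.** *Let the $f_j$ be $1$-bounded, supported in $J$, and of total variation at most $\lambda$. Suppose that $\|f_1\|_*\le1/\lambda$ and $|\Lambda(f)|\ge\delta$, where $0<\delta<1/2$. Then $\log\lambda\le C\log^{1/\gamma_n}(1/\delta)$.*

This implies Theorem A for the same $n$. Indeed,
$$\Lambda(f)-\Lambda(S_\lambda f)=\sum_{k\ge0}\big(\Lambda(S_{2^{k+1}\lambda}f)-\Lambda(S_{2^k\lambda}f)\big).$$
The $k$th summand is a sum of $n$ forms, each with one input $(S_{2^{k+1}\lambda}-S_{2^k\lambda})f_j$. Restrict the inputs to $J$, divide them by a constant, and relabel. They then satisfy the hypotheses on the inputs in Proposition 5, with $2^k\lambda$ in place of $\lambda$. So the $k$th summand is $O(\exp(-c\log^{\gamma_n}(2^k\lambda)))$, and we sum over $k$.

We prove Proposition 5 by induction on $n$. For $n=2$, integration by parts gives $|\Lambda(f)|\le C\|f_1\|_*$.

Let $n\ge3$. Any $n-1$ of the maps are nonresonant, so Theorem A holds for the corresponding forms $\Lambda'$. Note that $|S_\lambda f|\le C\lambda\|f\|_*$. Taking $\lambda=\rho^{-1/2}$, we see that for $O(1)$-bounded inputs,
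$$\|f_i\|_*=O(\rho)\text{ for some }i\quad\Longrightarrow\quad|\Lambda'(f)|\le\varepsilon(\rho):=C\exp\big(-c\log^{\gamma_{n-1}}(1/\rho)\big).\tag{7.1}$$

### Fourier control from the shorter pattern

Let $\mathcal I$ be the partition of $\mathbb R$ into the intervals $[k\rho,(k+1)\rho)$, and put
$$\|f\|_{(\rho)}=\sum_{I\in\mathcal I}\sup_\xi\Big|\int_If(y)e(\xi y)\,dy\Big|.$$

**Lemma 6.** *Let the $f_j$ be $1$-bounded and compactly supported, with total variation at most $\mu$. If $\rho$ is small and $1/\mu\le\rho\le s\le1$, then for each $i$,*
$$|\Lambda(f)|^2\le C\big(\|f_i\|_{(\rho)}+\mu\rho s+s^{-2}\varepsilon(\rho)\big).$$

*Proof.* Choose $k$ and $l$ so that $i,k,l$ are distinct, and use the coordinates $x_1=\varphi_i$, $x_2=\varphi_k$. Average the integral over shifts of $x_1$ by $[0,\rho]$, and apply Cauchy–Schwarz to remove $f_k$. This gives
$$|\Lambda(f)|^2\le C\rho+\frac C\rho\int_{-\rho}^\rho\Big|\int|\chi(x)|^2\prod_{j\ne k}f_j(\varphi_j(x))\,\overline{f_j(\varphi_j(x_1+t,x_2))}\,dx\Big|\,dt.$$

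Partition $\operatorname{supp}\chi$ into $O(s^{-2})$ cells $R=\{\varphi_i\in I',\ \varphi_l\in I''\}$, where $I'$ and $I''$ are intervals of length $s$. Pick $x_R\in R$. On $R$, replace $\varphi_j(x_1+t,x_2)$ by $\varphi_j(x)+t\,\partial_1\varphi_j(x_R)$. This moves the argument by $O(\rho s)$. Since
$$\int\sup_{|h|\le r}|f_j(y+h)-f_j(y)|\,dy\le2r\mu,$$
the total error is $O(\mu\rho s)$.

The integral over each cell is now an $(n-1)$-linear form with cutoff $|\chi|^2$. Its $i$th input is $1_{I'}D_t$, where $D_t(y)=f_i(y)\overline{f_i(y+t)}$.

Let $\mathbb ED_t$ be obtained by averaging $D_t$ over each interval of $\mathcal I$. Then $\|1_{I'}(D_t-\mathbb ED_t)\|_*\le4\rho$. By (7.1), replacing $D_t$ by $\mathbb ED_t$ costs at most $\varepsilon(\rho)$ per cell. After this replacement, the sum over cells is $O(\|\mathbb ED_t\|_1)$.

Finally, for each $I\in\mathcal I$, Cauchy–Schwarz and Plancherel give
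$$\frac1\rho\int_{-\rho}^\rho\Big|\int_ID_t\Big|\,dt\le C\rho^{-1/2}\,\|\widehat{f_i1_I}\|_\infty\,\|f_i1_{3I}\|_2\le C\|\widehat{f_i1_I}\|_\infty.$$
Summing over $I$ proves the lemma. ∎

### Proof of Proposition 5

We may assume that $\delta$ is small. Choose large constants $C_6,C_7$ in that order, and put
$$M=\exp\big(C_6\log^{2n-3}(1/\delta)\big),\qquad\rho=M/\lambda,\qquad s=M^{-2}.$$
Since $1/\gamma_n=(2n-3)/\gamma_{n-1}$, it suffices to derive a contradiction from
$$\log\lambda\ge C_7(\log M)^{1/\gamma_{n-1}}.\tag{7.2}$$

Below, exponents written $O(1)$ depend only on $n$. For $\lambda\le\mu\le\delta^{-O(1)}\lambda$, assumption (7.2) makes the two error terms in Lemma 6 at most $\delta^{-O(1)}/M$. If $C_6$ is large, they are negligible compared with all the powers of $\delta$ that occur.

*Step 1: replacing $f_2,\dots,f_n$ by local characters.* A *local character* is a compactly supported function equal to $c_Ie(\xi_Iy)$ on each $I\in\mathcal I$, where $|c_I|\le1$.

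Suppose that the current inputs have variation at most $\mu$, and that $|\Lambda|\ge\delta_1$. Define the dual function $F$ in position $i$ by
$$\Lambda(\dots,h,\dots)=\int hF.$$
In coordinates with $x_1=\varphi_i$, it is the integral in $x_2$ of $\chi$ times the other factors. So $F$ is supported in $J$, is $O(1)$-bounded, and has variation $O(\mu)$. By Cauchy–Schwarz,
$$\Lambda(\dots,\overline F,\dots)=\|F\|_2^2\ge c\delta_1^2.$$
Lemma 6 now gives $\|F\|_{(\rho)}\ge c\delta_1^4$.

Keep the intervals $I$ for which some $\xi_I$ satisfies $|\int_IF(y)e(\xi_Iy)\,dy|\ge c'\delta_1^4\rho$, where $c'$ is small, and take $\xi_I$ to maximize this quantity. Put $c_I=\xi_I=0$ on the other intervals. With suitable unimodular $c_I$ on the kept intervals, we obtain a local character $h_i$ such that
$$|\Lambda(\dots,h_i,\dots)|\ge c\delta_1^4.$$

Integration by parts gives $\rho|\xi_I|\le C\delta_1^{-4}(1+\operatorname{Var}_IF)$. Hence both $\sum_I\rho|\xi_I|$ and the variation of $h_i$ are $O(\delta_1^{-4}\mu)$.

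Do this for $i=2,\dots,n$ in turn. Let $\xi_i(y)$ be the step function of frequencies of $h_i$. We obtain $\delta_*=\delta^{O(1)}$ and $\mu=\delta^{-O(1)}\lambda$ with
$$|\Lambda(f_1,h_2,\dots,h_n)|\ge\delta_*,\qquad\int|\xi_i(y)|\,dy\le\mu.\tag{7.3}$$

*Step 2: the frequencies.* Put $\tau=\delta_*^2$. Use coordinates with $\varphi_1=x_1$, and cover $\operatorname{supp}\chi$ by a grid of squares of side $\tau\rho$. Discard the squares on which some $\varphi_j$ takes a value in $\rho\mathbb Z$, and those on which some $|\xi_j\circ\varphi_j|$ exceeds $\mu/\tau$. The discarded squares have total area $O(\tau)$.

On a remaining square the frequencies are constant. For any point $x$ of the square, the phase $\sum_{j\ge2}\xi_j\varphi_j$ differs from its linearization at $x$ by $O(\mu\tau\rho^2)=O(\tau)$. The gradient of this linearization is
$$(\zeta_1(x),\zeta_2(x))=\sum_{j=2}^n\xi_j(\varphi_j(x))\nabla\varphi_j(x).$$
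Also $\chi$ is constant on the square up to an error $O(\tau)$. After these approximations the integral over the square factors. Using $\|f_1\|_*\le1/\lambda$ in the $x_1$ integral, we bound the average of the integrand over the square by
$$C\tau+C\min\Big(1,\ \frac1{\tau M}+\frac{|\zeta_1(x)|}\lambda\Big)\,\min\Big(1,\ \frac1{\tau\rho|\zeta_2(x)|}\Big).$$

Since $M\ge\tau^{-2}$, this is $O(\tau)$ unless
$$|\zeta_1(x)|\ge\tau\lambda\qquad\text{and}\qquad|\zeta_2(x)|\le\frac1{\tau^2\rho}.$$
By (7.3), these two inequalities hold on a set of measure at least $c\delta_*$. On that set, the tuple $g=(\tau^2\rho\,\xi_j)_{j=2}^n$ satisfies
$$\Big|\sum_{j=2}^n\partial_2\varphi_j(x)\,g_j(\varphi_j(x))\Big|\le1,\qquad|g|(x)\ge c\tau^3M.$$

This operator is rigid by (2.2). Theorem C with $m=n-1$ gives
$$c\tau^3M\le\exp\big(C\log^{2n-3}(1/\delta)\big),$$
with $C$ independent of $C_6$. This is false for large $C_6$. Proposition 5 and Theorem A follow. ∎

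## 8. Proof of Theorem B

**(2).** By Lemma 1(a) and (2.2), the set $U'$ where the maps are transversal and nonresonant is open. It has full measure and the products are uniformly bounded, so it suffices to test against $\chi\in C_c^\infty(U')$.

For fixed $\lambda$, weak-$*$ convergence gives $S_\lambda f_j^\nu\to S_\lambda f_j$ pointwise and boundedly. Hence $\Lambda(S_\lambda f^\nu)\to\Lambda(S_\lambda f)$. Theorem A holds uniformly in $\nu$, so letting $\lambda\to\infty$ gives $\Lambda(f^\nu)\to\Lambda(f)$.

**(3).** Work near a point of $U'$. For each $j$, take coordinates $(\varphi_j,s_j)$, so that $X_j$ is a nonvanishing multiple of $\partial/\partial s_j$. Let $(\psi_k)$ be a smooth nonnegative partition of unity of mesh $h$ in $s_j$. Let $f_{j,k}^\nu(y)$ be the average of $u_j^\nu(y,\cdot)$ over $\operatorname{supp}\psi_k$.

The finite sum $\sum_k\psi_k(s_j)f_{j,k}^\nu(\varphi_j)$ is uniformly bounded. It differs from $u_j^\nu$ by $O(h)$ in $L^1$, uniformly in $\nu$, and the same bound holds for the weak limits. Apply (2) to each term in the product of these sums, and let $h\to0$.

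**(1).** Suppose that there is no resonance. No two gradients are everywhere dependent, since otherwise one $\varphi_i$ would locally be an analytic function of another. So the maps are transversal almost everywhere. At transversal points they are nonresonant, by Lemma 1(b) applied to the operator in (2.2). Now (2) applies.

Conversely, suppose that $\sum_jF_j\circ\varphi_j=0$ on a disc $\Delta$, with $F_k$ nonconstant. Put $f_j^\nu=e(\nu F_j)1_{\varphi_j(\Delta)}$, and pass to a weak-$*$ convergent subsequence. Then $f_k^\nu\rightharpoonup0$, while the product equals $1$ on $\Delta$. So the product is not weakly continuous. ∎

**Example.** Let $\varphi_j(x,t)=x+p_j(t)$ for $0\le j\le k$, where $p_0=0$ and the $p_j$ are analytic on an interval. Suppose that:

- $p_1',\dots,p_k'$ are linearly independent;
- $1,e^{ap_1},\dots,e^{ap_k}$ are linearly independent for every complex $a\ne0$.

For $k=2$, these are the first two hypotheses of [CZ].

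There is then no resonance. Near a transversal point, the tuples $(F_j')$ arising from complex-valued relations form a finite-dimensional space, by Lemma 1(b). This space is invariant under differentiation. If it were nonzero, it would contain an eigenvector $F_j'(y)=c_je^{ay}$. For $a\neq0$ this gives $\sum c_je^{ap_j}=0$. For $a=0$ it gives $\sum c_j=0$ and $\sum c_jp_j'=0$. Both cases contradict the hypotheses.

Thus Theorem B applies to all such curves, and Theorem A applies wherever the $p_j'(t)$ are distinct.
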